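\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, a4wide, enumerate}
\title{Geometric intersection of the Green currents of birational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\pu}{{\mathbb{P}^1}}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathcal{I}}
\newcommand{\tube}{\mathcal{T}}
\newcommand{\br}{\mathcal{B}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\geom}{\mathbin{\dot{\wedge}}}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}{Theorem}
\newtheorem*{coro}{Corollary}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1:} }{\hfill$\square$\par\medskip}

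\begin{document}

\begin{abstract}
We prove that the stable and unstable currents of a birational map of a rational surface, with dynamical degree $\lambda>1$, always have full geometric intersection. Hence every such map has a mixing hyperbolic measure of maximal entropy $\log\lambda$, which describes the distribution of its saddle points. Nothing is assumed about the recurrence of the indeterminacy points. This removes the hypotheses from two theorems of R.~Dujardin.
\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a bimeromorphic self-map of a compact K\"ahler surface $X$. The degrees of its iterates grow at an exponential rate $\lambda\geq1$, the {\em dynamical degree}, and $h_{top}(f)\leq\log\lambda$ \cite{ds1}. When $\lambda>1$, a conjecture of V.~Guedj \cite{gu} predicts that equality is achieved by a unique measure, which is mixing and hyperbolic and is the limit distribution of saddle orbits. The models are polynomial automorphisms of $\cc^2$ \cite{bls,bls2} and automorphisms of projective surfaces \cite{ca}.

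By the work of J.~Diller and C.~Favre \cite{df}, if $\lambda>1$ and $f$ is not conjugate to an automorphism, then $X$ is rational. After a birational conjugacy $f$ is algebraically stable, and it has two invariant currents $T^+$ and $T^-$. The difficulty is to intersect them. E.~Bedford and J.~Diller \cite{bd} did so under the condition
\begin{equation}\label{eq_bd}
\sum_{n\geq0}\lambda^{-n}\abs{\log\dist\big(f^n(I(f^{-1})),I(f)\big)}<\infty,
\end{equation}
where $I(\cdot)$ is the indeterminacy set. R.~Dujardin \cite{du} defined in all cases a {\em geometric intersection} $T^+\geom T^-$, by intersecting the disks which make up the two currents. He proved that this measure, {\em if it is not zero}, is mixing, hyperbolic and of entropy $\log\lambda$. Under (\ref{eq_bd}) he proved that it is not zero and that it describes saddle orbits, and he raised the problem of dispensing with (\ref{eq_bd}).

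The later constructions \cite{ddg2,ddg3,dv} also rest on energy conditions of this kind. M.~Jonsson and P.~Reschke \cite{jr} showed that (\ref{eq_bd}) holds, in a suitable model, for maps defined over a number field. Over $\cc$ it can fail (see \cite{fa,bu}). For arbitrary maps, periodic points are Zariski dense \cite{xie}, and at most $\lambda^n+o(\lambda^n)$ isolated ones have period $n$ \cite{dnt}. Recently M.~Luo and Q.~Zhou \cite{lz} proved that there is at most one {\em adapted} measure of entropy $\log\lambda$, that is, one which integrates the logarithm of the distance to the critical and indeterminacy sets. If it exists, periodic points equidistribute towards it. To our knowledge, even the positivity of $h_{top}(f)$ was open in general.

\medskip

Our starting point is that the failure of (\ref{eq_bd}) is itself a source of intersections. It forces $T^-$ to accumulate heavily at an indeterminacy point of $f$. Using Ahlfors' theory of covering surfaces, we deduce that $T^-$ contains disks arbitrarily close to an algebraic curve. The same holds for $T^+$, and the two algebraic curves can be made to meet.

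We normalize the currents by $\set{T^+}\cdot\set{T^-}=1$.

\begin{theo}\label{theo_main}
Let $f$ be an algebraically stable birational map of a rational surface, with $\lambda>1$. Then $\mu=T^+\geom T^-$ is a probability measure. It charges no curve and has the following properties.
\begin{enumerate}[\em i.]
\item It is invariant and mixing. It has local product structure along stable and unstable disks, and is Bernoulli.
\item At $\mu$-almost every point there are unit vectors $e^u,e^s$ such that, along a set of integers $n$ of density one,
$$\liminf\frac1n\log\abs{df^n(e^u)}\geq\frac{\log\lambda}{2},\qquad
\limsup\frac1n\log\abs{df^n(e^s)}\leq-\frac{\log\lambda}{2}.$$
\item $h_\mu(f)=h_{top}(f)=\log\lambda$.
\end{enumerate}
\end{theo}

The new assertion is the value of the mass. Items i--iii follow from \cite{du} once the mass is known to be positive.

\begin{coro}
Every bimeromorphic self-map of a compact K\"ahler surface has topological entropy $\log\lambda$.
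\end{coro}

Without (\ref{eq_bd}) there is no reason for $\log\norm{df}$ to be $\mu$-integrable, so Pesin's theory is not available to produce periodic points. We replace it by a shadowing property, proved with Schottky's and Montel's theorems.

\begin{theo}\label{theo_saddle}
Let $f$ be as in Theorem \ref{theo_main}, and let $\mathcal P_n$ be the set of saddle fixed points of $f^n$ which belong to $\supp\mu$. Then
$$\lambda^{-n}\sum_{a\in\mathcal P_n}\delta_a\longrightarrow\mu,$$
and $f^n$ has only $o(\lambda^n)$ other isolated fixed points.
\end{theo}

In particular saddle points are Zariski dense. Combined with \cite{lz}, the theorem shows that an adapted measure of entropy $\log\lambda$ must equal $\mu$. We do not prove uniqueness among non-adapted measures. For birational surface maps this is the part of Guedj's conjecture which remains open, with hyperbolicity understood as in ii.

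\medskip

The paper is organized as follows. Background is collected in \S\ref{sec_prelim}. Ahlfors' theory is applied in \S\ref{sec_islands}, and in \S\ref{sec_nonzero} we show that $\mu\neq0$, which already gives the Corollary. Shadowing is the subject of \S\ref{sec_shadow}. In \S\ref{sec_saddle} we prove Theorem \ref{theo_saddle} and compute the mass of $\mu$.

\section{Green currents and their laminar structure}\label{sec_prelim}

\subsection{The dynamical setting}
From now on $X$ is a smooth projective rational surface with a Fubini--Study form $\omega$, and $f$ is algebraically stable with $\lambda>1$. Put $I^\pm=I(f^{\pm1})$. Algebraic stability means that
$$\ii^+=\bigcup_{n\geq0}f^{-n}(I^+)\quad\text{and}\quad\ii^-=\bigcup_{n\geq0}f^n(I^-)$$
are disjoint countable sets. For $n\geq1$ the map $f^n$ is holomorphic outside $\ii^+$. Let $C(f^n)$ be the union of the curves it contracts. These curves are rational, their total degree is $O(\lambda^n)$, and they are sent to points of $\ii^-$. Outside $I(f^n)\cup C(f^n)$ the map $f^n$ is an injective local biholomorphism.

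We use the following facts from \cite{df} and \cite[\S2]{bd}. The positive closed currents $T^\pm$ satisfy $(f^{\pm1})^*T^\pm=\lambda T^\pm$. Their classes $\theta^\pm$ are nef, and $\theta^+\cdot\theta^-=1$. The Lelong numbers of $T^\pm$ vanish outside $\ii^\pm$, so these currents charge no curve. The currents of two algebraically stable models agree outside a curve, up to positive factors. Finally, for every smooth $(1,1)$-form $a$, closed or not,
\begin{equation}\label{eq_conv}
\lambda^{-n}(f^n)^*a\longrightarrow\langle T^-,a\rangle\,T^+,
\end{equation}
and symmetrically for $f^{-1}$ (see \cite[\S3]{dnt} for this version).

Almost every hyperplane section $L$ is smooth, irreducible, disjoint from $\ii^+\cup\ii^-$, and satisfies
\begin{equation}\label{eq_L}
\lambda^{-n}[f^{\pm n}(L)]\longrightarrow c_\mp T^\mp,\qquad c_\mp>0.
\end{equation}
To see (\ref{eq_L}), write $[L]=\omega+dd^cu_L$ with the standard potential, for which $\int\abs{u_L(z)}dL$ does not depend on $z$. Then $\sum\lambda^{-n}\norm{u_L\circ f^{\mp n}}_{L^1}<\infty$ for almost every $L$, and (\ref{eq_conv}) applies. We fix such an $L$.

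For $p\in I^+$ and $q\in I^-$ set
$$s^-(p)=\sum_{n\geq0}\lambda^{-n}\abs{\log\dist(f^{-n}p,I^-)},\qquad
s^+(q)=\sum_{n\geq0}\lambda^{-n}\abs{\log\dist(f^nq,I^+)}.$$
Condition (\ref{eq_bd}) is symmetric in $f$ and $f^{-1}$ (\cite[Theorem 5.2]{di}, see also \cite{bd,du}). So if it fails, both $s^+$ and $s^-$ take the value $\infty$.

\begin{prop}[{\cite[\S4]{bd}}]\label{prop_model}
If $f$ is not conjugate to an automorphism, it has an algebraically stable model in which, for all $p\in I^+$ and $q\in I^-$:
\begin{enumerate}[\em i.]
\item the curves $f(p)$ and $f^{-1}(q)$ satisfy $\theta^+\cdot f(p)>0$ and $\theta^-\cdot f^{-1}(q)>0$;
\item if $s^-(p)=\infty$, the local potentials of $T^-$ equal $-\infty$ at $p$, and if $s^+(q)=\infty$, those of $T^+$ equal $-\infty$ at $q$.
\end{enumerate}
\end{prop}

This model is obtained by contracting curves. In it, a nonpositive quasi-potential of $T^-$ satisfies $g^-=\gamma^-+\lambda^{-1}g^-\circ f^{-1}$ outside $I^-$, where $\gamma^-\leq A\log\dist(\cdot,I^-)+B$ with $A>0$. This gives ii.

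\subsection{Geometric intersection}
A current is {\em uniformly laminar} if it is locally an integral $\int[\Delta]\,d\tau(\Delta)$ over a family of disjoint holomorphic graphs, called {\em plaques}. For two such currents which charge no curve, $S^+\geom S^-$ is the integral, over pairs of plaques, of the Dirac masses at their isolated intersection points. Almost all these intersections are transverse \cite[Lemma 6.4]{bls}.

The currents $T^\pm$ are increasing limits of uniformly laminar currents, defined on varying open sets. A disk is {\em subordinate} to $T^\pm$ if it lies in a leaf of the support of a uniformly laminar current $S\leq T^\pm$. Two disks subordinate to the same current have no isolated intersection point. The restriction of $T^\pm$ to a compact family of disjoint subordinate graphs is uniformly laminar. For these facts see \cite{structure} and \cite[\S2]{du}. The results of \cite{du} that we need are the following.

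\begin{thm}[Dujardin]\label{thm_du}
There is a finite measure $\mu=T^+\geom T^-$, charging no curve, such that $\mu\geq S^+\geom S^-$ for all uniformly laminar $S^\pm\leq T^\pm$. It is carried by countably many sets $K^+\cap K^-$, where $K^\pm$ is a compact family of plaques subordinate to $T^\pm$, and on such a set it equals $T^+|_{K^+}\geom T^-|_{K^-}$. Moreover:
\begin{enumerate}[\em i.]
\item if {\em(\ref{eq_bd})} holds, then $\mu\neq0$;
\item if $\mu\neq0$, its normalization satisfies items {\em i--iii} of Theorem \ref{theo_main};
\item for almost every plaque $\Delta$ of $K^\pm$ and every $\Delta'\Subset\Delta$, the diameter of $f^{\pm n}(\Delta')$ tends to zero.
\end{enumerate}
\end{thm}

These are Proposition 4.3, Theorems 1 and 2, and Lemmas 3.2 and 3.4 in the arXiv version of \cite{du}. Note that the property $\mu\neq0$ does not depend on the algebraically stable model.

\section{Islands along an exceptional curve}\label{sec_islands}

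There is no dynamics in this section. Ahlfors' theory is a familiar way of finding disks in limits of curves \cite{bls,ca,dt}. Here we apply it to the small part of the curves which lies near one point.

Let $\varphi_n:L\to X$ be holomorphic maps from a compact connected Riemann surface of genus $g$, such that $d_n^{-1}(\varphi_n)_*[L]\to T$ with $d_n\to\infty$. We say that a holomorphic disk $D$ is {\em approached} by $(\varphi_n)$ if for every $\eta>0$ there is $c>0$ such that the following holds for infinitely many $n$: there are at least $cd_n$ univalent maps $\psi:D\to L$, with disjoint images, such that $\varphi_n\circ\psi$ is uniformly $\eta$-close to the inclusion of $D$. The constant $c$ may depend on $\eta$.

\begin{prop}\label{prop_islands}
Let $p$ be a point which lies on none of the curves $\varphi_n(L)$, and at which the potentials of $T$ equal $-\infty$. Let $\sigma:Y\to X$ be a composition of point blow-ups and $E\subset\sigma^{-1}(p)$ an irreducible curve. Then all but finitely many points of $E$ belong to a disk of $E$ which is approached by the lifts $\sigma^{-1}\circ\varphi_n$.
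\end{prop}

\begin{pf}
We first construct a retraction onto $E$. Take two disjoint small disks $\gamma_1,\gamma_2$ transverse to $E$ at general points, and let $F_i$ be an equation of the germ $\sigma(\gamma_i)$ at $p$. The divisor of $F_i\circ\sigma$ is $\gamma_i+Z_i$, with $Z_i$ supported on $\sigma^{-1}(p)$. The divisors $Z_1$ and $Z_2$ have the same intersection numbers with all components of $\sigma^{-1}(p)$, so they are equal by negative definiteness. Hence $\phi=F_1/F_2$ lifts to a holomorphic map from a neighborhood of $\sigma^{-1}(p)$ to $\pu$. It has degree one on $E$ and is constant on the other components. We use it to identify $E$ with $\pu$. The map $F=(F_1,F_2)$ is finite and proper from a neighborhood $\Omega$ of $p$ onto a ball of $\cc^2$, and $F^{-1}(0)=\set p$.

Let $D_1,\dots,D_{70}$ be round disks in $E$, whose closures are disjoint and miss the other components of $\sigma^{-1}(p)$. Assume that their boundaries contain no critical value of any $\phi\circ\varphi_n$. Any $70$ points of $E$ outside the other components are separated by such disks, so it is enough to prove that one $D_i$ is approached.

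\medskip
\noindent{\bf Choice of a scale.}
Let $\nu(t)$ be the mass of $F_*T$ in the ball of radius $t$, divided by $\pi t^2$. This function is nondecreasing. The potential of $F_*T$ is $-\infty$ at the origin, so $\int_0\nu(t)\,dt/t=\infty$ by Jensen's formula. In particular $\nu$ is positive and does not decay like a power of $t$. Given $\delta\in(0,1)$, there are therefore arbitrarily small $r$ with $\nu(5r)<(1+\delta)\nu(r/2)$. Fix one of them.

We view $F$ and $\phi$ as functions on $\varphi_n^{-1}(\Omega)$, and put $\Sigma_n(t)=\set{\norm F\leq t}\subset L$. Let $\pi t^2\nu_n(t)$ be the area of $F(\Sigma_n(t))$, counted with multiplicity. For large $n$,
\begin{equation}\label{eq_scale}
A:=\nu_n(r)\geq\tfrac12\nu(r/2)\,d_n,\qquad\nu_n(4r)\leq(1+\delta)A.
\end{equation}
Since $F$ does not vanish on $\Sigma_n(t)$, the Lelong--Jensen formula shows that $\nu_n(t)$ is also the mean number of sheets of $\phi:\Sigma_n(t)\to\pu$. Let $\ell(t)$ be the spherical length of $\phi(\partial\Sigma_n(t))$. By the coarea formula and the Schwarz inequality,
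$$\int_r^{2r}\ell(t)\,dt\leq C\big(\nu_n(2r)-\nu_n(r)\big)^{1/2}\big(r^2\nu_n(2r)\big)^{1/2}\leq C'r\sqrt\delta\,A,$$
with absolute constants. Choose a generic $t\in(r,2r)$ with $\ell:=\ell(t)\leq2C'\sqrt\delta A$. Put $\Sigma=\Sigma_n(t)$ and $S=\nu_n(t)\geq A$. The map $\phi$ is not constant on any component of $\Sigma$: otherwise $F$ would map this component onto a linear disk through $0$.

\medskip
\noindent{\bf Holes.}
Call {\em holes} the components of $L\setminus\Sigma$. By the maximum principle no hole is contained in $\Sigma_n(3r)$, so each one contains a point $\xi$ with $\norm{F(\xi)}=3r$. The component through $\xi$ of the preimage of the ball $B(F(\xi),r)$ stays in this hole and in $\Sigma_n(4r)$. Its image has area at least $\pi r^2$, by Lelong's inequality. So there are at most $16\nu_n(4r)\leq32A$ holes.

\medskip
\noindent{\bf Islands.}
An {\em island} is a component of $\phi^{-1}(D_i)$ which lies in $\Sigma$ and is mapped properly onto $D_i$. Let $N$ be the number of islands, and $N_1$ the number of those of degree one. Put $R=\pu\setminus\bigcup D_i$ and $\Sigma'=\Sigma\cap\phi^{-1}(R)$.

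We use Ahlfors' two theorems \cite{ah}, \cite[Chapter XIII]{ne}, with constants $h$ depending only on the $D_i$. The first says that the mean number of sheets of $\Sigma$ over $R$, or over $D_i$, differs from $S$ by at most $h\ell$. The second says that a component of $\Sigma'$, with Euler characteristic $\chi$, mean number of sheets $S'$ over $R$ and relative boundary length $\ell'$, satisfies $\max(-\chi,0)\geq68S'-h\ell'$. Summing over the components, we bound the first Betti number:
$$b_1(\Sigma')\geq68S-h\ell.$$
On the other hand, the homology sequence of the pair $(L,\Sigma')$ and duality give $b_1(\Sigma')\leq2g+b_0(L\setminus\Sigma')$. A component of $L\setminus\Sigma'$ either contains a hole or is an island. Hence $N\geq68S-32A-2g-h\ell$. The degrees of the islands add up to at most $70S+h\ell$, and to at least $2N-N_1$. Therefore
$$N_1\geq66S-64A-4g-3h\ell\geq2A-4g-3h\ell.$$
If $\delta$ was chosen small in terms of $h$, then $N_1\geq A$ for large $n$. So one of the disks $D_i$ has at least $A/70$ islands of degree one.

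Some index $i$ occurs for arbitrarily small $r$ and, for each of these $r$, for infinitely many $n$. The islands give sections of $\phi$ over $D_i$ with values in $\set{\norm{F\circ\sigma}\leq2r}$. As $r\to0$ such sections converge uniformly to the inclusion of $D_i$, because $\phi^{-1}(\overline{D_i})\cap\sigma^{-1}(p)=\overline{D_i}$. By (\ref{eq_scale}), $D_i$ is approached.
\end{pf}

\section{The geometric intersection is not zero}\label{sec_nonzero}

\begin{thm}\label{thm_nonzero}
The measure $T^+\geom T^-$ is never zero.
\end{thm}

By Theorem \ref{thm_du}.i we may assume that $f$ is not conjugate to an automorphism, that we are in the model of Proposition \ref{prop_model}, and that (\ref{eq_bd}) fails there. The definition of approached disks will be applied to the sequences $f^n|_L$ and $f^{-n}|_L$, with $d_n=\lambda^n$.

\begin{lem}\label{lem_cross}
There are smooth disks $\Delta^-$ and $\Delta^+$, approached by $(f^n|_L)$ and $(f^{-n}|_L)$ respectively, which have an isolated intersection point.
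\end{lem}

\begin{pf}
The finite set $\set{p\in I^+,\ s^-(p)=\infty}$ is not empty. It contains no periodic point of $f^{-1}$. If it contains $f^{-k}(p_1)$, with $p_1\in I^+$, then it contains $p_1$. So it has an element $p$ which is not of the form $f^{-k}(p_1)$ with $p_1\in I^+$ and $k\geq1$. The curve $f(p)$ is then disjoint from $\ii^+$: at a point of $f(p)\cap\ii^+$, the map $f^{-1}$ would be holomorphic with value $p$. Choose a component $V^-$ of $f(p)$ with $\theta^+\cdot V^->0$.

Write $f=\sigma'\circ\sigma^{-1}$, where $\sigma,\sigma':Y\to X$ are birational morphisms. Then $V^-=\sigma'(E)$ for a component $E$ of $\sigma^{-1}(p)$. The curves $f^n(L)$ miss $p$, because $L$ misses $\ii^+$. By (\ref{eq_L}) and Proposition \ref{prop_model}, Proposition \ref{prop_islands} applies. Composing with $\sigma'$, we find that all but finitely many points of $V^-$ belong to a smooth disk of $V^-$ approached by $(f^n|_L)$.

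In the same way we get an irreducible curve $V^+$, contracted by $f$ and disjoint from $\ii^-$, with $\theta^-\cdot V^+>0$. All but finitely many of its points belong to a smooth disk of $V^+$ approached by $(f^{-n}|_L)$.

By (\ref{eq_conv}),
$$\lambda^{-k}\,(f^k)^*V^+\cdot V^-\longrightarrow(\theta^-\cdot V^+)(\theta^+\cdot V^-)>0.$$
As $f^k$ is holomorphic near $V^-$, for every large $k$ there is $a_k\in V^-$ with $b_k=f^k(a_k)\in V^+$. Since $f^{-k}$ is holomorphic at $b_k$, the map $f^k$ is a local biholomorphism at $a_k$.

The points $a_k$ are pairwise distinct. Indeed, if $a_k=a_l$ with $k<l$, then $f^{l-k}$ is a local biholomorphism at $b_k$, whereas it contracts $V^+$. For the same reason the $b_k$ are pairwise distinct. Also $f^k(V^-)\neq V^+$, since otherwise $f^{k+1}$ would contract $V^-$ and could not be a local biholomorphism at $a_{k+1}$.

For $k$ large, $a_k$ and $b_k$ thus avoid the two finite exceptional sets. We take for $\Delta^+$ a small disk of $V^+$ around $b_k$, and for $\Delta^-$ the image under $f^k$ of a small disk of $V^-$ around $a_k$.
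\end{pf}

\begin{pf}[Proof of Theorem \ref{thm_nonzero}]
Choose local coordinates in which $\Delta^+$ and $\Delta^-$ contain graphs over a neighborhood of the closed unit disk $\overline\dd$, meeting only above $0$. Fix $\eta$ small. For infinitely many $n$, the curve $f^n(L)$ contains at least $c\lambda^n$ graphs over $\dd$ close to $\Delta^-$, coming from disjoint subsets of $L$. Likewise $f^{-n}(L)$ contains graphs close to $\Delta^+$. By Rouch\'e's theorem, two graphs from opposite families have an isolated intersection point, and so do their limits. It remains to extract uniformly laminar currents from these families.

Mark the $O(\lambda^n)$ points of $L\cap C(f^n)$. Away from them $f^n|_L$ is injective. For some $M$ independent of $n$, at least half of our graphs carry at most $M$ marked points. Adding arbitrary marks, we regard each of these as an element of the compact space of pairs (bounded graph, point of $\overline\dd{}^M$). Give each the weight $\lambda^{-n}$, and let $\varsigma^-$ be a cluster value of the resulting measures. It is nonzero, and $\int[\Delta]\,d\varsigma^-\leq c_-T^-$ by (\ref{eq_L}). Define $\varsigma^+$ similarly.

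If the graphs through some point have positive $\varsigma^\pm$-measure, then $T^\pm$ has a positive Lelong number there, so the point is in $\ii^\pm$. Hence $\varsigma^-$-almost every graph avoids $\ii^+$, and each of its marked points then lies on a $\varsigma^+$-negligible set of graphs. The symmetric statement holds too. By Fubini's theorem, there are elements of $\supp\varsigma^+$ and $\supp\varsigma^-$ whose graphs meet above a point $t\in\dd$ which is a mark of neither.

Take a small disk $D\ni t$ and small open neighborhoods $\mathcal N^\pm$ of these two elements, in which all marks stay away from $\overline D$. For a given $n$, the approximating graphs which belong to $\mathcal N^-$ are pairwise disjoint over $D$. By Hurwitz' theorem the graphs in $\mathcal N^-\cap\supp\varsigma^-$ are disjoint or equal over $D$. The same is true in $\mathcal N^+$. Thus
$$S^\pm=c_\pm^{-1}\int_{\mathcal N^\pm}[\Delta|_D]\,d\varsigma^\pm\leq T^\pm$$
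are nonzero uniformly laminar currents. If $\mathcal N^\pm$ are small enough, each plaque of $S^+$ has an isolated intersection with each plaque of $S^-$. Hence $T^+\geom T^-\geq S^+\geom S^->0$.
\end{pf}

\begin{pf}[Proof of the Corollary]
The upper bound is in \cite{ds1}, so assume $\lambda>1$. It suffices to find, on some bimeromorphic model, invariant probability measures which charge no curve and have entropy arbitrarily close to $\log\lambda$. Such measures can be transported to $X$, where their entropy is at most $h_{top}(f)$ (see \cite[\S4]{du}). If $X$ is rational, use Theorems \ref{thm_nonzero} and \ref{thm_du}.ii. Otherwise $f$ is conjugate to an automorphism, and we use Yomdin's theorem and the variational principle. An ergodic measure of positive entropy charges no curve, since automorphisms of curves have zero entropy.
\end{pf}

\section{Shadowing}\label{sec_shadow}

Let $\Gamma_n$ be the set of pairs $(z,f^nz)$ such that $f^n$ is a local biholomorphism at $z$. We show that near a $\mu$-typical pair, $\Gamma_n$ is close to the product of a stable and an unstable plaque. The study of periodic points through the geometry of $\Gamma_n$ goes back to Dinh and Sibony \cite{ds3}, who use other tools.

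\subsection{Boxes}
Fix a Zariski open set $X_0\subset X$, identified with the complement of a curve in $\cc^2$. Write $\dd_r=D(0,r)$. A {\em box} consists of affine coordinates $(x,y)$ on $\cc^2$, with $\overline{\dd}{}_5^2\subset X_0$, and of two compact families of disjoint graphs,
$$K^+=\set{x=w(y)},\qquad K^-=\set{y=v(x)},\qquad w,v:\dd_5\to\dd_{1/4}.$$
We use the same letters for the unions of these graphs, and the {\em plaques} will be their restrictions to $\dd_4$. We require two properties.
\begin{enumerate}[(a)]
\item $T^\pm|_{K^\pm}=\int[\Delta]\,d\tau^\pm(\Delta)$, where $\tau^\pm$ is a nonzero measure with support $K^\pm$. It necessarily has no atom.
\item For all $n\geq1$, $f^{\pm n}$ is a local biholomorphism along the closed plaques of $K^\pm$, and the diameters of their images tend to $0$ uniformly as $n\to\infty$.
\end{enumerate}
Two plaques of opposite families meet transversally at one point. So $P=K^+\cap K^-$ is homeomorphic to $K^+\times K^-$, and $\mu|_P=\tau^+\otimes\tau^-$. We denote the box by $P$. For $z\in P$, let $W(z)\in K^+$ and $U(z)\in K^-$ be the plaques through $z$. Let $W_r(z)$ and $U_r(z)$ be their parts defined by $\abs{y-y(z)}<r$ and $\abs{x-x(z)}<r$.

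Countably many boxes cover a set of full $\mu$-measure. Property (a) is obtained by rescaling at transverse intersection points. As for (b), almost every plaque of $K^+$ misses the finite set $I(f^n)$. Almost every plaque also misses $C(f^n)$, for otherwise $T^+$ would have a positive Lelong number at a point of $\ii^-$. Then (b) follows from Theorem \ref{thm_du}.iii and Egorov's theorem, after passing to compact subfamilies.

Let $P,\tilde P$ be two boxes and $z\in P\cap f^{-n}\tilde P$. Since subordinate disks have no isolated intersections, $f^n$ maps the germs of plaques at $z$ to the germs of plaques at $f^nz$. By (b), for large $n$,
\begin{equation}\label{eq_markov}
f^n(W(z))\subset\tilde W(f^nz),\qquad f^{-n}(\tilde U(f^nz))\subset U(z).
\end{equation}
We measure a subset of $P$ contained in one plaque of $K^-$ by the $\tau^+$-measure of the plaques through it. If $A$ is such a set and $f^n(A)\subset\tilde P$ lies in one plaque of $\tilde K^-$, then the invariance of $T^+$ gives
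\begin{equation}\label{eq_jac}
\tau^+(A)=\lambda^{-n}\,\tilde\tau^+(f^nA).
\end{equation}

Let $D\ni z$ and $\tilde D\ni f^nz$ be disks. We say that $\Gamma_n$ {\em $\eta$-shadows} $D\times\tilde D$ if there is a holomorphic map $\Phi:D\times\tilde D\to\Gamma_n$ which fixes $(z,f^nz)$ and is uniformly $\eta$-close to the inclusion in $X\times X$.

\begin{prop}\label{prop_shadow}
Let $P$ be a box and $\eta>0$. Then $\Gamma_n$ $\eta$-shadows $W_3(z)\times U_3(f^nz)$ for all $z\in P\cap f^{-n}P$ outside a set whose $\mu$-measure tends to $0$ as $n\to\infty$.
\end{prop}

\subsection{Tubes}
We will use Schottky's theorem repeatedly: a holomorphic function on a disk which omits two given values is bounded, on a smaller disk, in terms of its value at any point of the smaller disk.

Two disjoint graphs $x=w(y)$ and $x=w^*(y)$ over $\dd_4$ define a coordinate and a family of {\em tubes},
$$\zeta=\frac{x-w(y)}{w^*(y)-w(y)},\qquad\tube(H,\rho)=\set{\abs\zeta<H,\ \abs y<\rho}.$$
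The next lemma says that a curve which avoids the graphs cannot enter many tubes.

\begin{lem}\label{lem_tubes}
There is an absolute constant $H\geq2$ with the following property. Let $Z\subset\cc^2$ be an algebraic curve of degree $d$, whose components have geometric genus at most $g$. Consider a family of pairs $(w,w^*)$ such that $Z$ avoids both graphs and meets $\tube(2,1)$. If the tubes $\tube(H,3)$ are pairwise disjoint, the family has at most $C(g)d$ members.
\end{lem}

\begin{pf}
We may discard the horizontal lines contained in $Z$, since they miss $\set{\abs y<4}$. On the compact normalization of $Z$, mark the points at infinity and the critical points of $y$. Let $e_b$ be the local degree of $y$ at a marked point $b$. By the Riemann--Hurwitz formula, $\sum e_b\leq C(g)d$.

For an unmarked point $a$ with $\abs{y(a)}<3$, let $R(a)\leq1$ be the largest radius such that the local inverse of $y$ at $a$ extends to $D(y(a),R(a))$ with unmarked values. Let $\beta$ be the pull-back by $y$ of the area measure of $\dd_3$, divided by $R$. If $R(a)<1$, then $a$ is joined to a marked point $b$ by a lift of a segment of length $R(a)=\abs{y(a)-y(b)}$. The points joined in this way to a given $b$ project at most $e_b$-to-one, so they contribute at most $2\pi e_b$ to $\beta$. Thus $\beta$ has mass at most $9\pi d+2\pi\sum e_b$.

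It now suffices to show that $\beta(\tube(H,3))\geq2/3$ for each pair. On the part $\set{\abs y<4}$ of the normalization, $\zeta$ omits $0$ and $1$, and its poles are marked. Apply the maximum principle to $1/\zeta$. For each $t\in(1,2)$ we obtain a point $a$ with $\abs{y(a)}=t$ and $\abs{\zeta(a)}<2$. It is unmarked except for finitely many $t$. By Schottky's theorem $\abs\zeta<H$ on the lift of $D(y(a),R(a)/2)$, where $H$ is absolute. On this lift $R\leq\frac32R(a)$, and it contains an arc of $\set{\abs y=t}$ of length at least $R(a)$. So the integral of $\abs{dy}/R$ over $\set{\abs y=t}\cap\tube(H,3)$ is at least $2/3$. We conclude by integrating in $t$.
\end{pf}

\subsection{Proof of the shadowing property}
We begin with small disks.

\begin{lem}\label{lem_local}
Let $P,\tilde P$ be boxes and $\e>0$. There is $r>0$ such that, for every $\eta>0$ and all large $n$, $\Gamma_n$ $\eta$-shadows $W_r(z)\times\tilde U_r(f^nz)$ for all $z\in P\cap f^{-n}\tilde P$ outside a set of $\mu$-measure at most $\e$.
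\end{lem}

\begin{pf}
Put $G=P\cap f^{-n}\tilde P$, with $n$ large, and write $\tilde z=f^nz$. The plaques of $K^-$ and $\tilde K^-$ are parametrized by $x$ and $\tilde x$. By (\ref{eq_markov}), the restriction of $f^{-n}$ to $\tilde U(\tilde z)$ is then a univalent function $h_z:\dd_4\to\dd_4$. Let $\kappa(t)$ be the supremum of the $\tilde\tau^+$-measures of the closed disks of radius $t$ in the plaques of $\tilde K^-$. By compactness and the absence of atoms, $\kappa(t)\to0$ as $t\to0$. Below, $C$ denotes constants independent of $n$ and of two small parameters $t_1<t_2$.

\medskip
\noindent{\bf Companions.}
A {\em companion} of $z\in G$ is a point $z^*\in G$ such that $f^nz^*\in\tilde U(\tilde z)$ and
$$t_1\leq\abs{\tilde x(f^nz^*)-\tilde x(\tilde z)}\leq t_2.$$
It lies on $U(z)$. In a disk of diameter $t_2$ of a plaque $\tilde U$, the images of the points without companion are at mutual distance less than $t_1$. By invariance of $\mu$, the points without companion have measure at most $Ct_2^{-2}\kappa(t_1)$. Given a companion, we denote by $\tube_z$ the tubes defined by the plaques $w=W(z)$ and $w^*=W(z^*)$.

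\medskip
\noindent{\bf Most tubes are free.}
Let $X_1\subset X_0$ be the set where neither $\tilde x$ nor $\tilde y$ takes the values $6,7$. Let $Z_n$ be the complement in $\cc^2$ of the set of $a\in X_0$ such that $f^n$ is a local biholomorphism at $a$ and $f^n(a)\in X_1$. As $X_1$ is affine, Hartogs' theorem shows that $Z_n$ has no isolated point. Its components lie in $\cc^2\setminus X_0$, in $C(f^n)$, or in the strict transform of $X\setminus X_1$. So $Z_n$ is a curve of degree $O(\lambda^n)$ whose components have bounded genus. By (b), it avoids $W(z)$ for every $z\in G$.

Call $z$ {\em good} if it has a companion for which $\tube_z(2,1)$ misses $Z_n$. The good points form a compact set, as do the points which have a companion. Let $B$ be the set of points which have a companion and are not good. Fix a plaque $U\in K^-$. For each $z\in B\cap U$ choose a companion, and put $d(z)=\abs{x(z^*)-x(z)}$.

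We claim that there is an absolute constant $H_1$ such that, for $z,z_1\in B\cap U$,
\begin{equation}\label{eq_qs}
\tube_z(H,3)\cap\tube_{z_1}(H,3)\neq\emptyset\ \Longrightarrow\ \abs{x(z_1)-x(z)}\leq H_1\max(d(z),d(z_1)).
\end{equation}
Indeed, suppose the tubes meet above $y_0$. Exchanging the two points if necessary, we have $\abs{w_1-w}\leq2H\abs{w^*-w}$ at $y_0$, where $w_1=W(z_1)$. The function $(w_1-w)/(w^*-w)$ is constant or omits $0$ and $1$, so by Schottky's theorem it is bounded at $y(z)$. The plaques have slope at most $1/19$ over $\dd_{1/4}$. Hence $\abs{w_1-w}$ and $\abs{w^*-w}$, evaluated at $y(z)$, are within a factor $2$ of $\abs{x(z_1)-x(z)}$ and $d(z)$. This proves (\ref{eq_qs}).

By Vitali's lemma, we can select disjoint disks among the $\overline D(x(z),H_1d(z))$, $z\in B\cap U$, whose dilates by $5$ cover $B\cap U$. By (\ref{eq_qs}) and Lemma \ref{lem_tubes}, there are at most $C\lambda^n$ of them. For small $t_2$, Koebe's theorem shows that the dilated disk around $z$ is contained in $h_z(D(\tilde x(\tilde z),Ct_2))$. By (\ref{eq_jac}), its intersection with $G$ has $\tau^+$-measure at most $\lambda^{-n}\kappa(Ct_2)$. Summing, then integrating over $U$, we get $\mu(B)\leq C\kappa(Ct_2)$.

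We now fix $t_2$, and then $t_1$, so that the points of $G$ which are not good have measure at most $\e$.

\medskip
\noindent{\bf Good points are shadowed.}
Let $z_j$ be a good point for the time $n_j\to\infty$. It is enough to show that along a subsequence, $W_r(z_j)\times\tilde U_r(\tilde z_j)$ is $o(1)$-shadowed, for some $r$ depending only on $t_1$. We may assume that $z_j\to z$ and $\tilde z_j\to\tilde z$. Put $y_0=y(z)$ and $t_0=\tilde x(\tilde z)$, and let $w$ and $\tilde v$ be the graphs of $W(z)$ and $\tilde U(\tilde z)$. By (b) we have $z_j^*\to z$, so $w_j$ and $w_j^*$ both converge to $w$. Consider
$$g_j(\zeta,y)=f^{n_j}\big(w_j(y)+\zeta(w_j^*(y)-w_j(y)),\,y\big),\qquad(\zeta,y)\in\dd_2\times\dd_1,$$
written in the coordinates $(\tilde x,\tilde y)$. Both components omit $6$ and $7$, and $g_j(0,y)\to\tilde z$ by (b). So the $g_j$ satisfy universal bounds on compact sets, and we may assume $g_j\to g=(g^1,g^2)$. The Jacobian of $g_j$ has no zero, while that of $g$ vanishes on $\set{\zeta=0}$. By Hurwitz' theorem the Jacobian of $g$ vanishes identically.

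Next we show that $g$ is not constant. Let $v_j$ be the graph of $U(z_j)$, and put $x_j=x(z_j)$, $x_j^*=x(z_j^*)$. On $U(z_j)$ we have $\zeta=(x-w_j\circ v_j(x))/(w_j^*-w_j)\circ v_j(x)$. The derivative of $w_j^*-w_j$ tends to $0$, and the denominator at $x_j$ is comparable to $x_j^*-x_j$. Since $\zeta=0$ at $x_j$ and $\zeta=1$ at $x_j^*$, it follows that
$$\zeta=\frac{x-x_j}{x_j^*-x_j}+o(1)\qquad\text{when }\abs{x-x_j}=O(\abs{x_j^*-x_j}).$$
By Koebe's theorem, $\zeta\circ h_{z_j}$ therefore converges, after extraction, to a univalent function $k$ on $\dd_4$. It vanishes at $t_0$ and equals $1$ at a point whose distance to $t_0$ lies in $[t_1,t_2]$. Hence $\abs{k'(t_0)}\leq2/t_1$. Passing to the limit in $f^{n_j}\circ f^{-n_j}=\mathrm{id}$ gives
\begin{equation}\label{eq_slice}
g(k(t),y_0)=(t,\tilde v(t))\quad\text{for $t$ near }t_0.
\end{equation}
In particular $\abs{\partial_\zeta g^1(0,y_0)}\geq t_1/2$.

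By the implicit function theorem and the universal bounds, there is $r=r(t_1)$ such that for large $j$ the equation $g_j^1(\zeta,y)=t$ has a unique small solution $\zeta_j(y,t)$ when $\abs{y-y_0}<2r$ and $\abs{t-t_0}<2r$. These solutions converge to the solution $\zeta(y,t)$ of $g^1=t$. As the Jacobian of $g$ vanishes, $g^2(\zeta(y,t),y)$ does not depend on $y$. By (\ref{eq_slice}) it equals $\tilde v(t)$. Thus the maps
$$\Phi_j(y,t)=\Big(\big(w_j(y)+\zeta_j(y,t)(w_j^*(y)-w_j(y)),\,y\big),\ g_j(\zeta_j(y,t),y)\Big)\in\Gamma_{n_j}$$
converge to $\big((w(y),y),(t,\tilde v(t))\big)$. They send $(y(z_j),\tilde x(\tilde z_j))$ to $(z_j,\tilde z_j)$, so they are the required shadowing maps.
\end{pf}

\begin{pf}[Proof of Proposition \ref{prop_shadow}]
Given $\e>0$, choose finitely many boxes $P_i$ whose union misses a set of measure at most $\e$. Apply Lemma \ref{lem_local} to all pairs $(P_i,P_j)$, with a common radius $r$ and with exceptional sets of total measure at most $\e$. By (b) and (\ref{eq_markov}) we can fix $k$ such that, for $z\in P$,
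$$f^k(W(z))\subset W_r(f^kz)\ \text{ if }f^kz\in P_i,\qquad f^{-k}(U(z))\subset U_r(f^{-k}z)\ \text{ if }f^{-k}z\in P_j.$$
Let $\eta'>0$ and let $n$ be large. For $z\in P\cap f^{-n}P$ outside a set of measure $3\e$, the points $f^kz$ and $f^{n-k}z$ belong to $\bigcup P_i$, and there is a map $\Phi'$ by which $\Gamma_{n-2k}$ $\eta'$-shadows $W_r(f^kz)\times U_r(f^{n-k}z)$. The map $\Psi=f^k\times f^{-k}$ is a biholomorphism near the closure of the union of the products of plaques of $P$. If $\eta'$ is small enough, independently of $n$ and $z$, then $\Psi^{-1}\circ\Phi'\circ\Psi$ is defined on $W_3(z)\times U_3(f^nz)$, takes its values in $\Gamma_n$, and is $\eta$-close to the inclusion.
\end{pf}

\section{Saddle points and total mass}\label{sec_saddle}

Let $m>0$ be the mass of $\mu$. Fix a box $P$ and a small $\eta>0$. A {\em branch} of $f^n$ is a subset of $\Gamma_n$ of the form
$$\br=\set{\big((\alpha(x',y),y),\ (x',\beta(x',y))\big),\ (x',y)\in\dd_2^2},$$
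where $\alpha,\beta$ are holomorphic, $\abs{\alpha-w(y)}<\eta$ for some $w\in K^+$, and $\abs{\beta-v(x')}<\eta$ for some $v\in K^-$. These are crossed mappings of degree one in the sense of \cite{ho}. By the identity principle, distinct branches are disjoint. Let $N_n$ be their number.

If $v:\dd_2\to\dd_{1/2}$ is holomorphic, then for each $x'$ the equation $y=v(\alpha(x',y))$ has a unique solution, by the Schwarz lemma. So $\br$ carries a part of the graph of $v$ onto a single graph of the same kind, its {\em transform}. Vertical graphs are transformed backwards in the same way.

We count branches by means of mixing, as in \cite{bls2}.

\begin{lem}\label{lem_count}
$\displaystyle\liminf_{n\to\infty}\lambda^{-n}N_n\geq\mu(P)/m$.
\end{lem}

\begin{pf}
Suppose that $\Phi$ shadows $W_3(z)\times U_3(f^nz)$ closely enough. Then the map $\Phi$, followed by the projection to $(x',y)$, is close to the identity, so it can be inverted over $\dd_2^2$. Hence $(z,f^nz)$ lies on a branch. By Proposition \ref{prop_shadow} and mixing, the set of $z\in P\cap f^{-n}P$ for which this happens has measure $\mu(P)^2/m+o(1)$.

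Let $G_\br$ be the set of those $z$ which correspond to a given branch $\br$, and let $U\in K^-$. If $z\in G_\br\cap U$, the transform of $U$ has the same germ at $f^nz$ as $U(f^nz)$, so it lies in this plaque. Thus $f^n(G_\br\cap U)$ is contained in a single plaque, and (\ref{eq_jac}) gives $\tau^+(G_\br\cap U)\leq\lambda^{-n}\tau^+(K^+)$. Integrating over $U$ we get $\mu(G_\br)\leq\lambda^{-n}\mu(P)$, and the lemma follows.
\end{pf}

\begin{lem}\label{lem_fixed}
Each branch contains a point $(a,a)$, where $a\in\mathcal P_n$ and $\dist(a,P)=O(\eta)$.
\end{lem}

\begin{pf}
The map $(\alpha,\beta):\dd_2^2\to\dd_{1/2}^2$ contracts the Kobayashi distance of $\dd_2^2$ by a factor $1/4$. It has a fixed point $a$, which is fixed by $f^n$ and is $O(\eta)$-close to the intersection of the graphs of $w$ and $v$. The eigenvalues $t$ of $df^n_a$ are the roots of
$$(1-t\,\partial_{x'}\alpha)(t-\partial_y\beta)=t\,\partial_y\alpha\,\partial_{x'}\beta.$$
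By Cauchy's estimates, $\partial_{x'}\alpha$ and $\partial_y\beta$ are $O(\eta)$, and $\abs{\partial_y\alpha\,\partial_{x'}\beta}\leq1/9$. So one root is $O(\eta)$, as is the inverse of the other, and $a$ is a saddle.

To see that $a\in\supp\mu$ we argue as in \cite[\S9]{bls} and \cite{du}. Transform $K^-$ forwards and $K^+$ backwards, $j$ times each. The resulting families carry nonzero uniformly laminar currents dominated by $T^-$ and $T^+$, and their plaques cross. So $\supp\mu$ contains the midpoint $z_0$ of an $f^n$-orbit $(z_i)_{\abs i\leq j}$ in $\dd_{1/2}^2$ with $(z_i,z_{i+1})\in\br$. Its coordinates satisfy $x_i=\alpha(x_{i+1},y_i)$ and $y_{i+1}=\beta(x_{i+1},y_i)$. The Kobayashi distances $e_i$ from $z_i$ to $a$ therefore satisfy $e_i\leq\frac14\max(e_{i-1},e_{i+1})$. Hence $e_0=O(4^{-j})$, and we let $j\to\infty$.
\end{pf}

\begin{pf}[Proof of Theorems \ref{theo_main} and \ref{theo_saddle}]
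In view of Theorems \ref{thm_nonzero} and \ref{thm_du}, we have to prove that $\mathcal P_n$ equidistributes towards $\mu/m$ and that $m=1$. We will use twice the following remark: a measure $\varrho$ such that $\varrho(P)\geq c\mu(P)$ for every box satisfies $\varrho\geq c\mu$. Indeed, every compact rectangle of positive measure in a box contains a box of the same measure, so the inequality extends to all Borel subsets of boxes.

\medskip
\noindent{\bf Equidistribution.}
By \cite[Theorem 1.2]{dnt}, $f^n$ has at most $\lambda^n+o(\lambda^n)$ isolated fixed points, counted with multiplicity. So a cluster value $\varrho$ of $\lambda^{-n}\sum_{a\in\mathcal P_n}\delta_a$ has mass at most $1$. Lemmas \ref{lem_count} and \ref{lem_fixed}, with $\eta\to0$, give $\varrho(P)\geq\mu(P)/m$ for every box. Hence $\varrho=\mu/m$. In particular $\#\mathcal P_n\sim\lambda^n$, and the remaining isolated fixed points number $o(\lambda^n)$.

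\medskip
\noindent{\bf The mass is at least one.}
Let $\psi^\pm$ be cut-off functions supported in $\dd_2^2$, with $\psi^+=1$ near $K^+\cap\set{\abs y\leq1}$ and $\psi^-=1$ near $K^-\cap\set{\abs x\leq1}$. Put
$$a^+=\psi^+\tfrac i2\,dy\wedge d\bar y,\qquad a^-=\psi^-\tfrac i2\,dx\wedge d\bar x.$$
If $\eta$ is small, each branch contributes at least $\pi^2$ to $\int a^+\wedge(f^n)^*a^-$. From Lemma \ref{lem_count} and (\ref{eq_conv}) we obtain
$$\pi^2\mu(P)/m\leq\langle T^+,a^+\rangle\langle T^-,a^-\rangle.$$
Let $\psi^\pm$ decrease to the indicator functions of the two compact sets. By (a), the right hand side tends to $\pi^2\tau^+(K^+)\tau^-(K^-)=\pi^2\mu(P)$. Thus $m\geq1$.

\medskip
\noindent{\bf The mass is at most one.}
We use the theory of densities of \cite{ds2}. Let $\Theta$ be a tangent current to $T^+\otimes T^-$ along the diagonal of $X\times X$. Since $T^\pm$ charge no curve, $\Theta$ has h-dimension zero \cite[\S2]{dnt}. It is therefore the pull-back, to the normal bundle, of a positive measure $\varrho$ on the diagonal, of mass $\theta^+\cdot\theta^-=1$.

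In the coordinates of a box, $\Theta$ is the limit of the images of $T^+\otimes T^-$ under $(z,z')\mapsto(z,t(z'-z))$, along a sequence $t\to\infty$. Now
$$T^+\otimes T^-\geq\iint[W\times U]\,d\tau^+(W)\,d\tau^-(U).$$
By transversality, the images of $W\times U$ converge to the fiber over the point $W\cap U$. Fatou's lemma gives $\varrho(P)\geq\mu(P)$. Hence $\varrho\geq\mu$ and $m\leq1$.
\end{pf}

\end{document}
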